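\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\hh}{\mathrm{h}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{Beckner's constant in Fourier analysis on lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a dimension-free inverse theorem for the Hausdorff--Young inequality on $\Z^d$, for every real exponent $q>2$. It has polynomial bounds, and it shows that each dimension in which a function is spread out costs a factor arbitrarily close to Beckner's Euclidean constant. We give three consequences. First, we find the asymptotically sharp range of the Hausdorff--Young inequality for functions supported on the lattice points of an arbitrary convex body, uniformly in the dimension. To leading order it depends only on the largest number of collinear lattice points in the body. Second, we obtain a version of the weak polynomial Freiman--Ruzsa theorem for additive energies of all real orders, with Beckner's constant in the dimension bound and with a proof that does not use Marton's conjecture. Third, we obtain a lattice form of the Beckner--Hirschman entropic uncertainty principle.
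\end{abstract}

\maketitle

\section{Introduction}

The best constant in the Hausdorff--Young inequality decays exponentially with the dimension on $\R^d$, by Beckner's theorem \cite{Bec75}, while on $\Z^d$ it equals $1$. Crmari\'c, Kova\v{c}, and Shiraki \cite{CKS25} showed that on the binary cube $\{0,1\}^d$ there is a gain in the exponents instead, and they determined it exactly. They also asked which other restrictions on the support lead to such a gain. We prove an inequality for all functions on $\Z^d$ which expresses the gain in terms of Beckner's constant and which needs no product structure.

\subsection{The Hausdorff--Young inequality}
Throughout the paper $q\in(2,\infty)$ and
\[ \frac1p+\frac1q=1,\qquad \theta:=\frac12-\frac1q,\qquad B:=\Big(\frac{p^{1/p}}{q^{1/q}}\Big)^{1/2}<1,\qquad b:=\ln\frac1B . \]
All Fourier transforms use the kernel $e^{-2\pi i x\cdot\xi}$. Beckner's inequality is
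\begin{equation}\label{eq:Beckner}
\|\widehat F\|_{\mathrm L^q(\R^k)}\leq B^k\|F\|_{\mathrm L^p(\R^k)},
\end{equation}
with equality for Gaussians. A \emph{flat} is a nonempty affine subspace of $\R^d$. Single points and $\R^d$ itself are included.

\begin{theorem}\label{thm:main}
For every $q\in(2,\infty)$ there is $c_q\in(0,1)$ with the following property. If $\eps\in(0,1)$ and $c=c_q\eps^{14}$, then for every $d$ and every finitely supported $f\colon\Z^d\to\mathbb C$ one has
\begin{equation}\label{eq:main}
\|\widehat f\|_{\mathrm L^q(\T^d)}\leq \|f\|_{\ell^p}^{1-c}\,\max_{W\text{ a flat}} B^{(1-\eps)\dim W}\|f\one_W\|_{\ell^p}^{c}.
\end{equation}
\end{theorem}

In particular, if $\|\widehat f\|_q\geq e^{-K}\|f\|_p$, then some flat $W$ satisfies
\[ \dim W\leq \frac{K}{(1-\eps)b},\qquad \|f\one_W\|_p\geq e^{-K/c}\|f\|_p . \]
The number $B$ cannot be replaced by a smaller one, as the samples $f(x)=\varphi(x/n)$ of smooth functions on $\R$ show.

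Charalambides and Christ \cite{CC11} treated the case of small $K$, in which $f$ is concentrated at one point; see also Eisner and Tao \cite{ET12}. For large $K$ the closest result is the weak polynomial Freiman--Ruzsa theorem. After work of Manners \cite{Man15} and of Green, Manners, and Tao \cite{GMT25}, it was obtained by Gowers, Green, Manners, and Tao \cite[Theorem 1.3]{GGMT25} from their proof of Marton's conjecture. Together with the Balog--Szemer\'edi--Gowers theorem and interpolation, it leads to estimates like \eqref{eq:main} with some constant below $1$ in place of $B^{1-\eps}$. That route does not reach the Euclidean constant.

Our proof does not use \cite{GGMT25}, and it recovers the theorem just mentioned. For real $\kappa>1$ and finite $A\subset\Z^d$ put, as in \cite{CKS25},
\[ E_\kappa(A):=\|\widehat{\one_A}\|_{\mathrm L^{2\kappa}(\T^d)}^{2\kappa},\qquad\text{and let}\qquad M_\kappa:=\frac{(2\kappa-1)^{\kappa-1/2}}{(2\kappa)^{\kappa-1}} . \]

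\begin{corollary}\label{cor:energy}
Let $\kappa>1$, $\eps\in(0,1)$, and $K\geq1$. If a finite nonempty set $A\subset\Z^d$ satisfies $E_\kappa(A)\geq|A|^{2\kappa-1}/K$, then there is a flat $W$ with
\[ \dim W\leq(1+\eps)\frac{\ln K}{\ln M_\kappa},\qquad |A\cap W|\geq K^{-C_\kappa\eps^{-14}}|A| , \]
where $C_\kappa$ depends only on $\kappa$.
\end{corollary}

For the usual additive energy we have $M_2=3\sqrt3/4$. The lattice balls of large radius studied by Long \cite{Lon26} show that this constant is optimal.

Letting $q\to2^+$ gives an uncertainty principle. We write $\HH$ for the Shannon entropy and $\hh$ for the differential entropy, both with natural logarithms.

\begin{corollary}\label{cor:entropy}
For every $\eps\in(0,1)$ there is $c>0$ such that, for every $d$ and every finitely supported $f\colon\Z^d\to\mathbb C$ with $\|f\|_2=1$,
\[ \hh(|\widehat f|^2)+\HH(|f|^2)\geq\min_{W\text{ a flat}}\Big((1-\eps)\Big(\ln\frac e2\Big)\dim W+c\ln\frac1{\|f\one_W\|_2}\Big). \]
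\end{corollary}

The number $\ln(e/2)$ is the constant in the Beckner--Hirschman inequality on $\R$.

\subsection{Restricted supports}
For $S\subseteq\Z^d$ let $\gamma_q(S)$ be the supremum of those $\gamma\in[0,1/p)$ for which
\begin{equation}\label{eq:improved}
\|\widehat f\|_{\mathrm L^q(\T^d)}\leq\|f\|_{\ell^s},\qquad \frac1s=\frac1p-\gamma,
\end{equation}
holds for all $f$ with finite support contained in $S$. By duality, \eqref{eq:improved} is also the Fourier restriction estimate $\|\widehat g\|_{\ell^{s'}(S)}\leq\|g\|_{\mathrm L^p(\T^d)}$. In this notation \cite[Theorem 1]{CKS25} gives
\[ \gamma_q(\{0,1\}^d)=\frac1p-\frac1q\log_2\binom q{q/2}. \]

\begin{theorem}\label{thm:sets}
Let $q\in(2,\infty)$ and let $n\geq2$ be an integer.
\begin{enumerate}
\item If $S\subseteq\Z^d$ satisfies $|S\cap W|\leq n^{\dim W}$ for every flat $W$, then
\[ \gamma_q(S)\geq\frac{\max\{c_q',\ b-C_q(\ln n)^{-1/14}\}}{\ln n}, \]
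where $c_q',C_q>0$ depend only on $q$.
\item If $S$ is the set of lattice points of a convex body in $\R^d$, and $n$ is the largest number of collinear points of $S$, then
\[ \gamma_q(S)=\frac{b+o(1)}{\ln n}\quad\text{as }n\to\infty, \]
uniformly in the dimension and in the body.
\end{enumerate}
\end{theorem}

For the cubes $S=\{0,\ldots,n-1\}^d$ and $q=4$, the second statement was conjectured by Shao \cite{Sha24}. Shao and Sun \cite{SS26} proved it for these cubes and all even integers $q$. Their proof reduces to $d=1$ by tensorization and then applies Gabriel's rearrangement theorem. The first step is unavailable for general convex bodies, and the second for other values of $q$.

\subsection{The main ingredients}
Let $X$ be a random vector in $\R^d$ with finitely many values, and let $Z$ be an independent standard Gaussian vector. For a positive semidefinite matrix $T$ put $Y=T^{1/2}X+Z$ and
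\[ I_X(T):=I(X;Y)=\hh(Y)-\hh(Z),\qquad m_X(T):=\E\operatorname{Cov}(T^{1/2}X\mid Y). \]
The eigenvalues of $m_X(T)$ lie in $[0,1]$. An eigenvalue close to $1$ marks a direction in which $X$, observed at resolution $T$, looks like Lebesgue measure. The first lemma says that every such direction costs almost a factor $B$.

\begin{lemma}\label{lm:gain}
Let $X$ take finitely many values in $\Z^d$ and let $\eps\in(0,1/4]$. Suppose that, for some positive definite $T$, the matrix $m_X(T)$ has at least $k\geq1$ eigenvalues exceeding $1-2\eps^4$. Then every $G$ with $\|G\|_{\mathrm L^p(\T^d)}=1$ satisfies
\[ \E\ln|\widehat G(X)|+\frac1q\HH(X)\leq-k(b-2\eps). \]
\end{lemma}

The second lemma finds a flat when there are few such directions. We write $S_N$ for the sum of $N$ independent copies of $X$.

\begin{lemma}\label{lm:flat}
Let $X$ take finitely many values in $\R^d$, let $\delta\in(0,1/2)$, and put $N=\lceil16\delta^{-2}\rceil$. Suppose that, for every positive definite $T$, at most $j$ eigenvalues of $m_X(T)$ exceed $1-2\delta$. Then some flat $W$ with $\dim W\leq j$ satisfies
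\[ \ln\frac1{\mathbb P(X\in W)}\leq\frac2\delta\big(\HH(S_N)-\HH(X)\big)+1 . \]
\end{lemma}

The usual passage to a subset of small doubling multiplies $K$ by a constant, and this would destroy the constant $b$. The third lemma multiplies it only by $1+\eps$. From now on $C$ denotes positive constants that depend only on $q$ and may change from line to line.

\begin{lemma}\label{lm:BSG}
Let $A\subset\Z^d$ be finite and nonempty, $K\geq1$, and $\eps\in(0,1/4]$. Suppose that $|f|\leq\one_A$ and $\|\widehat f\|_q\geq e^{-K}|A|^{1/p}$. Then there are $D\subseteq A$ and $G$ with $\|G\|_{\mathrm L^p(\T^d)}=1$ such that
\[ |D|\geq e^{-CK}|A|,\qquad |D+D|\leq e^{CK\ln(1/\eps)}|D|, \]
and $|\widehat G(x)|\geq e^{-(1+\eps)K-C}|D|^{-1/q}$ for all $x\in D$.
\end{lemma}

Several ideas are borrowed. The combination of \eqref{eq:Beckner} with Minkowski's inequality on a product group goes back to Beckner \cite{Bec75} and Lieb \cite{Lie90}. Lemma \ref{lm:flat} rests on a dimension-free form of the principle behind Hochman's inverse theorem \cite{Hoc14}, that repeated convolution saturates every scale which carries entropy. The adaptive choice of Gaussian observations in its proof is inspired by Eldan's stochastic localization \cite{Eld13}. The extremal subset in the proof of Lemma \ref{lm:BSG} is akin to Shkredov's connected sets \cite{Shk08}.

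We use the following standard facts; see \cite{GSV05,PV06}.
\begin{itemize}
\item[(G1)] The Jacobian matrix of $y\mapsto\E[T^{1/2}X\mid Y=y]$ is $\operatorname{Cov}(T^{1/2}X\mid Y=y)$. The Fisher information matrix of $Y$ is $\mathrm{Id}-m_X(T)$.
\item[(G2)] The function $I_X$ is continuous and nondecreasing in $T$. On positive definite matrices $I_X$ and $m_X$ are smooth, and the derivative of $I_X$ at $T$ in the direction $T^{1/2}ET^{1/2}$ is $\frac12\tr(m_X(T)E)$.
\end{itemize}

\subsection{A comment on sharpness}
Theorem \ref{thm:sets} is sharp asymptotically. It does not give the exact value of $\gamma_q(S)$ for a fixed $n$, and so it does not contain the exact binary result of \cite{CKS25}. We have not tried to optimize the exponent $14$.

\section{Proof of Theorem \ref{thm:main} assuming Lemmata \ref{lm:gain}--\ref{lm:BSG}}\label{sec:main}

\subsection{Functions of constant modulus}
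Suppose that $|f|=\one_A$ with $A\neq\emptyset$, and put
\[ K:=1+\ln\frac{|A|^{1/p}}{\|\widehat f\|_q}\geq1 . \]
Let $0<\eps\leq\min\{1,b\}/4$. Take $D$ and $G$ from Lemma \ref{lm:BSG}, and let $X$ be uniformly distributed on $D$. Then
\[ \E\ln|\widehat G(X)|+\frac1q\HH(X)\geq-(1+\eps)K-C . \]
By Lemma \ref{lm:gain}, no matrix $m_X(T)$ has more than $((1+\eps)K+C)/(b-2\eps)$ eigenvalues exceeding $1-2\eps^4$. We may therefore apply Lemma \ref{lm:flat} with $\delta=\eps^4$. Pl\"unnecke's inequality \cite[Section 6.5]{TV06} gives
\[ \HH(S_N)-\HH(X)\leq N\ln\frac{|D+D|}{|D|}\leq C\eps^{-9}K . \]
Since $|D|\geq e^{-CK}|A|$, we obtain a flat $W$ with
\[ K\geq(1-C\eps)\,b\dim W-C,\qquad K\geq C^{-1}\eps^{13}\ln\frac{|A|}{|A\cap W|}. \]
Add these inequalities with weights $1-\eps$ and $\eps$, and then replace $\eps$ by $\eps/C$. For every $\eps\in(0,1)$, and for $c=c_q\eps^{14}$ with a suitable $c_q$, the result is
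\[ \|\widehat f\|_q\leq C\,|A|^{1/p}B^{(1-\eps)\dim W}\Big(\frac{|A\cap W|}{|A|}\Big)^{c/p}. \]
Denote the right hand side of \eqref{eq:main} by $R(f)$. We have shown that, in every dimension,
\begin{equation}\label{eq:weak}
\|\widehat f\|_q\leq C\,R(f)\quad\text{if $|f|$ is constant on the support of $f$.}
\end{equation}

\subsection{General functions}
The functional $R$ is monotone in $|f|$, and it satisfies $R(f\otimes g)\leq R(f)R(g)$. Indeed, let $W'$ be the projection of a flat $W$ to the first factor. The fibers of $W$ over $W'$ are flats of dimension $\dim W-\dim W'$, so
\[ \|(f\otimes g)\one_W\|_p\leq\|f\one_{W'}\|_p\max_{\dim W''=\dim W-\dim W'}\|g\one_{W''}\|_p . \]
Suppose that $f$ is supported on $a$ points. Then $|f^{\otimes l}|$ takes at most $(l+1)^a$ nonzero values. Applying \eqref{eq:weak} on each level set gives
\[ \|\widehat f\|_q^l\leq C(l+1)^aR(f)^l . \]
We take $l$-th roots and let $l\to\infty$ to obtain \eqref{eq:main}.

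\section{Proof of Lemma \ref{lm:gain}}

Let $g_t$ be the centered Gaussian density on $\R^k$ with covariance $t\,\mathrm{Id}$, and put $\lambda:=1-\theta\eps$. In this section $Z$ and $Z'$ are standard Gaussian vectors in $\R^k$, independent of each other and of all other variables.

\subsection{An estimate on one Gaussian window}
Let $\xi\mapsto G(\xi)$ be any function in $\mathrm L^p(\T^d)$, let $L\colon\R^d\to\R^k$ be linear, and let $y_0\in\R^k$. Put $u_x:=Lx-y_0$. Let $V$ be a random vector with finitely many values in $\Z^d$ and with law $\mu$. We claim that
\begin{equation}\label{eq:window}
\E\ln|\widehat G(V)|+\frac1q\HH(V)\leq\ln\|G\|_p-k(b-\eps)+\theta\Delta,
\end{equation}
where
\[ \Delta:=\frac k2\ln(2\pi)+\frac{\E|u_V|^2}{2\lambda}-\hh(u_V+\eps^{3/2}Z'). \]
All functions of $x$ in this subsection live on the support of $\mu$.

For such a function $f$ and for $\beta\in\T^d$ define
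\[ F_\beta(y):=\sum_xf(x)e^{-2\pi i\beta\cdot x}g_\eps(y-u_x),\qquad y\in\R^k. \]
Then $|\widehat{F_\beta}(\eta)|=|\widehat f(\beta+L^{\mathsf T}\eta)|\,\widehat{g_\eps}(\eta)$. Apply \eqref{eq:Beckner} to each $F_\beta$, and then H\"older's inequality with $1/p=1/2+\theta$ and $\|g_1^\theta\|_{1/\theta}=1$. This gives
\begin{equation}\label{eq:lift}
\|\widehat f\|_q\|\widehat{g_\eps}\|_q=\big\|\|\widehat{F_\beta}\|_q\big\|_{\mathrm L^q_\beta}\leq B^k\big\|\|F_\beta\,g_1^{-\theta}\|_2\big\|_{\mathrm L^q_\beta}.
\end{equation}
Completing the square, we find
\[ g_1(y)^{-\theta}g_\eps(y-u_x)=\lambda^{k/2}v(x)\,g_{\lambda\eps}(\lambda y-u_x),\qquad v(x):=(2\pi)^{k\theta/2}e^{\theta|u_x|^2/(2\lambda)}. \]
Put $t:=\lambda\eps-\eps^2>0$ and
\[ \mathcal T(\sigma,\psi)(\beta,\eta):=\widehat\sigma(\beta+L^{\mathsf T}\eta)\,\psi(\eta)\,\widehat{g_{\eps^2}}(\eta). \]
By the substitution $y\mapsto y/\lambda$ and Plancherel's theorem, the last norm in \eqref{eq:lift} equals $\|\mathcal T(fv,\widehat{g_t})\|_{\mathrm L^q_\beta\mathrm L^2_\eta}$. We bound it by interpolation between two estimates.

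First let $w_0:=\mu^{1/2}$. Plancherel's theorem on $\T^d$ gives
\begin{equation}\label{eq:end0}
\|\mathcal T(\sigma,\psi)\|_{\mathrm L^2_\beta\mathrm L^2_\eta}\leq\|\psi\|_2\quad\text{if }|\sigma|\leq w_0 .
\end{equation}
Next let $\varrho$ be the density of $u_V+\eps^{3/2}Z'$, and put
\[ w_1(x):=\mu(x)\exp\Big(-\frac12\,\E\ln\varrho(u_x+\eps^{3/2}Z')\Big). \]
By Jensen's inequality,
\[ \mu(x)\,\E\Big[\varrho(u_x+\eps^{3/2}Z')^{-1/2}g_{\eps^2}(y-u_x-\eps^{3/2}Z')\Big]\geq e^{-k\eps/2}w_1(x)g_{\eps^2}(y-u_x). \]
The sum of the left hand side over $x$ is $(\varrho^{1/2}\ast g_{\eps^2})(y)$, and this function has $\mathrm L^2$ norm at most $1$. Hence $\|\sum_xw_1(x)g_{\eps^2}(\cdot-u_x)\|_2\leq e^{k\eps/2}$. Plancherel's theorem on $\R^k$ now gives
\begin{equation}\label{eq:end1}
\|\mathcal T(\sigma,\psi)\|_{\mathrm L^\infty_\beta\mathrm L^2_\eta}\leq e^{k\eps/2}\|\psi\|_\infty\quad\text{if }|\sigma|\leq w_1 .
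\end{equation}

Suppose that $|f|\leq w:=w_0^{1-2\theta}w_1^{2\theta}/v$. Consider the analytic family
\[ z\mapsto\mathcal T\big(fv\,(w_1/w_0)^{z-2\theta},\ \widehat{g_t}^{\,q(1-z)/2}\big),\qquad 0\leq\operatorname{Re}z\leq1 . \]
Estimate \eqref{eq:end0} applies on the line $\operatorname{Re}z=0$, and \eqref{eq:end1} applies on the line $\operatorname{Re}z=1$. Since $1-2\theta=2/q$, complex interpolation at $z=2\theta$ yields
\[ \|\mathcal T(fv,\widehat{g_t})\|_{\mathrm L^q_\beta\mathrm L^2_\eta}\leq e^{\theta k\eps}\|\widehat{g_t}\|_q . \]
Also,
\[ \frac{\|\widehat{g_t}\|_q}{\|\widehat{g_\eps}\|_q}=\big(1-(1+\theta)\eps\big)^{-k/(2q)}\leq e^{k\eps/2}. \]
Thus \eqref{eq:lift} shows that $\|\widehat f\|_q\leq e^{-k(b-\eps)}$ whenever $|f|\leq w$.

Choose the phases of $f$ suitably and use $\sum_xf\widehat G=\int\widehat f\,G$. We obtain
\[ \sum_xw(x)|\widehat G(x)|\leq e^{-k(b-\eps)}\|G\|_p . \]
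By Jensen's inequality, the logarithm of the left hand side is at least $\E\ln(w|\widehat G|/\mu)(V)$. Finally, the definitions of $w_0$, $w_1$, and $v$ give
\[ \E\ln\frac{w(V)}{\mu(V)}=\frac1q\HH(V)-\theta\Delta . \]
This proves \eqref{eq:window}.

\subsection{Choice of the linear map}
Let $X$, $T$, and $G$ be as in the lemma. We may assume that $\widehat G(X)$ never vanishes. Let the rows of the $k\times d$ matrix $P$ be orthonormal eigenvectors of $m_X(T)$ with eigenvalues exceeding $1-2\eps^4$. The score of a projection is the conditional expectation of the projected score. Therefore, by (G1), the Fisher information of $PT^{1/2}X+Z$ is at most $2\eps^4k$.

Fisher information decreases when independent Gaussian noise is added. By de Bruijn's identity, raising the variance of the noise from $1$ to $\eps^{-3}$ thus raises the entropy by at most $\eps k$. After rescaling, $L:=\eps^{3/2}PT^{1/2}$ satisfies
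\begin{equation}\label{eq:level}
\hh(Y)-\hh(Y')\leq\eps k,\qquad\text{where } Y:=LX+Z,\quad Y':=LX+\eps^{3/2}Z'.
\end{equation}

\subsection{Averaging over the windows}
Write $g_1^{1/q}=\widehat\phi$. Then $\phi$ is a Gaussian, so $B^k\|\phi\|_p=\|\widehat\phi\|_q=1$. For $y\in\R^k$ define
\[ G_y(\xi):=\int_{\R^k}G(\xi+L^{\mathsf T}\eta)\,\phi(\eta)\,e^{-2\pi i\eta\cdot y}\dd\eta , \]
so that $\widehat{G_y}(x)=\widehat G(x)\,g_1(y-Lx)^{1/q}$. Minkowski's inequality, followed by \eqref{eq:Beckner} for each fixed $\xi$, gives
\[ \big\|\|G_y\|_{\mathrm L^p_\xi}\big\|_{\mathrm L^q_y}\leq\big\|\|G_y(\xi)\|_{\mathrm L^q_y}\big\|_{\mathrm L^p_\xi}\leq B^k\|G\|_p\|\phi\|_p=1 . \]
Consequently,
\begin{equation}\label{eq:Gibbs}
\E\ln\|G_Y\|_p\leq-\frac1q\hh(Y),\qquad \E\ln|\widehat{G_Y}(X)|=\E\ln|\widehat G(X)|-\frac1q\hh(Z),
\end{equation}
where the first relation follows from Jensen's inequality.

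Apply \eqref{eq:window} to $G_y$, with $y_0=y$ and with $\mu$ the law of $X$ given $Y=y$. Then average over $y$. We have $\E|LX-Y|^2=k$. Moreover, \eqref{eq:level} and $\hh(Y\mid Y')\geq\hh(Z)$ give
\[ \hh(Y'\mid Y)=\hh(Y')+\hh(Y\mid Y')-\hh(Y)\geq\frac k2\ln(2\pi e)-\eps k . \]
The average of $\Delta$ is therefore at most $\eps k+\frac k2(\lambda^{-1}-1)\leq2\eps k$. Using \eqref{eq:Gibbs} and $\theta<1/2$, we arrive at
\[ \E\ln|\widehat G(X)|+\frac1q\big(\HH(X\mid Y)+\hh(Y)-\hh(Z)\big)\leq-k(b-2\eps). \]
The expression in parentheses on the left equals $\HH(X)$, and the lemma follows.

\section{Proof of Lemma \ref{lm:flat}}

We first show that summation pushes every eigenvalue of $m_X$ that is not too small towards $1$. The symbol $\preceq$ denotes the usual order on symmetric matrices.

\begin{lemma}\label{lm:saturation}
Let $N\geq2$ and $r=N^{-1/2}$. For every positive definite $T$, with $m=m_X(T)$,
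\[ m_{S_N}(rT)\succeq m(m+2r)^{-1}. \]
\end{lemma}

\begin{proof}
Replacing $X$ by $T^{1/2}X$, we may assume that $T=\mathrm{Id}$. Write $S_N=X_1+\cdots+X_N$. Let $Z,Z_1,\ldots,Z_N$ be standard Gaussian vectors, independent of each other and of the $X_i$. Put
\[ U_i:=\sqrt r\,Z+\sqrt{1-r}\,Z_i,\qquad \Psi_i:=X_i-\E[X_i\mid X_i+U_i],\qquad \Psi:=\sum_{i=1}^N\Psi_i . \]
Each $U_i$ is a standard Gaussian vector, so $\E\Psi_i\Psi_i^{\mathsf T}=\E\Psi_iX_i^{\mathsf T}=m$.

The vector $X_i+U_i$ is a sufficient statistic for $X_i$ given the two observations $\sqrt r\,X_i+Z$ and $\sqrt{1-r}\,X_i+Z_i$. Hence $\Psi_i$ has conditional mean zero given $\sqrt r\,X_i+Z$ and all $X_l$ with $l\neq i$. In particular, it is orthogonal to these $X_l$ and to every square integrable function of $\sqrt r\,S_N+Z$. It follows that
\begin{equation}\label{eq:cross}
\E\,\Psi\,\Xi^{\mathsf T}=Nm,\qquad\text{where } \Xi:=S_N-\E[S_N\mid\sqrt r\,S_N+Z].
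\end{equation}

Let $F(u):=\E[\Psi_1\mid U_1=u]$. Then $\E F(U_1)=0$ and $\E F(U_1)F(U_1)^{\mathsf T}\preceq m$. By (G1) the mean of the Jacobian matrix of $F$ is $-m$, so the component of degree one in the Hermite expansion of $F$ is $-mu$. For $i\neq l$ the vectors $U_i$ and $U_l$ have correlation $r$. By Mehler's formula, the component of degree $a$ then contributes with the factor $r^a$, so
\[ \E\Psi_i\Psi_l^{\mathsf T}=\E F(U_i)F(U_l)^{\mathsf T}\preceq rm^2+r^2m . \]
Since $1/N=r^2$, we conclude that
\begin{equation}\label{eq:cov}
\E\Psi\Psi^{\mathsf T}\preceq Nm+N^2(rm^2+r^2m)=N^2r\,m(m+2r).
\end{equation}
Put $Q:=(Nr)^{-1}(m+2r)^{-1}$. By \eqref{eq:cross} and \eqref{eq:cov},
\[ 0\preceq\E(\Xi-Q\Psi)(\Xi-Q\Psi)^{\mathsf T}\preceq\E\,\Xi\,\Xi^{\mathsf T}-r^{-1}m(m+2r)^{-1}. \]
It remains to note that $m_{S_N}(r\,\mathrm{Id})=r\,\E\,\Xi\,\Xi^{\mathsf T}$.
\end{proof}

We turn to Lemma \ref{lm:flat}. We may assume that $j$ is an integer with $0\leq j<d$. Put $\mathcal D:=\HH(S_N)-\HH(X)$, and write $S_N=X+S'$ with $S'$ independent of $X$. By the data processing inequality,
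\begin{equation}\label{eq:data}
I_{S_N}(T)-I_X(T)=I(S';T^{1/2}S_N+Z)\leq I(S';S_N)=\mathcal D
\end{equation}
for every $T$.

We now increase the resolution in the directions where $m_X$ is not close to $1$. Take a smooth function $\chi\colon\R\to[0,1]$ that equals $1$ on $(-\infty,1-2\delta]$ and $0$ on $[1-\delta,\infty)$. Solve the equation
\[ \dot T_t=T_t^{1/2}\chi(m_t)T_t^{1/2},\qquad m_t:=m_X(T_t),\qquad T_0=\tau\,\mathrm{Id}, \]
where $\tau>0$ is so small that $(1+2/\delta)I_X(T_0)\leq1$. Since $0\preceq\dot T_t\preceq T_t$, the solution exists for all $t\geq0$ and satisfies $\tau\,\mathrm{Id}\preceq T_t\preceq\tau e^t\,\mathrm{Id}$.

The choice of $N$ gives $2r\leq\delta/2$. Thus $x+2r\leq1-\delta/2$ whenever $\chi(x)\neq0$. By (G2) and Lemma \ref{lm:saturation},
\begin{align*}
\frac{\mathrm d}{\mathrm dt}I_{S_N}(rT_t)&\geq\frac12\tr\big(m_t(m_t+2r)^{-1}\chi(m_t)\big)\\
&\geq\Big(1+\frac\delta2\Big)\frac12\tr\big(m_t\chi(m_t)\big)=\Big(1+\frac\delta2\Big)\frac{\mathrm d}{\mathrm dt}I_X(T_t).
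\end{align*}
Integrating and using \eqref{eq:data}, we get
\[ \Big(1+\frac\delta2\Big)\big(I_X(T_t)-I_X(T_0)\big)\leq I_{S_N}(rT_t)\leq I_{S_N}(T_t)\leq I_X(T_t)+\mathcal D . \]
Hence the information stays bounded:
\begin{equation}\label{eq:bounded}
I_X(T_t)\leq\frac{2\mathcal D}\delta+1\quad\text{for all }t\geq0 .
\end{equation}

On the other hand, the hypothesis gives
\[ \frac{\mathrm d}{\mathrm dt}\ln\det T_t=\tr\chi(m_t)\geq d-j . \]
The largest $d-j-1$ eigenvalues of $T_t$ are each at most $\tau e^t$. The product of the other $j+1$ eigenvalues is therefore at least $\tau^{j+1}e^t$. Consequently,
\[ T_t\succeq\tau e^{t/(j+1)}P_t \]
for some orthogonal projection $P_t$ of rank $d-j$. Let $P$ be a limit point of $P_t$ as $t\to\infty$. By (G2) and \eqref{eq:bounded} we have $I_X(aP)\leq2\mathcal D/\delta+1$ for every $a>0$. Since $X$ has finitely many values, letting $a\to\infty$ gives
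\[ \HH(PX)\leq\frac{2\mathcal D}\delta+1 . \]
The most likely value of $PX$ has probability at least $e^{-\HH(PX)}$. Its preimage under $P$ is the required flat of dimension $j$.

\section{Proof of Lemma \ref{lm:BSG}}

\subsection{An extremal subset}
Among the pairs $(A',f')$ with $\emptyset\neq A'\subseteq A$ and $|f'|\leq\one_{A'}$, choose one that maximizes $\|\widehat{f'}\|_q/|A'|^{1/2}$. The ordinary Hausdorff--Young inequality gives
\[ |A'|^\theta\geq\frac{\|\widehat{f'}\|_q}{|A'|^{1/2}}\geq e^{-K}|A|^\theta . \]
Thus $|A'|\geq e^{-K/\theta}|A|$ and $\|\widehat{f'}\|_q\geq e^{-K}|A'|^{1/p}$. We may therefore assume that $(A,f)$ is itself a maximizing pair. With $\Lambda:=\|\widehat f\|_q$, this means that
\begin{equation}\label{eq:extremal}
\|\widehat\sigma\|_q\leq\Lambda\Big(\frac{|A'|}{|A|}\Big)^{1/2}\quad\text{whenever } |\sigma|\leq\one_{A'},\ A'\subseteq A .
\end{equation}

Put $G:=\Lambda^{1-q}|\widehat f|^{q-2}\overline{\widehat f}$. Then $\|G\|_p=1$ and $\sum_A|\widehat G|\geq\sum f\widehat G=\Lambda$. By \eqref{eq:extremal} and H\"older's inequality, the sum of $|\widehat G|$ over $A\setminus\{x\}$ is at most $\Lambda(1-1/|A|)^{1/2}$. Hence
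\begin{equation}\label{eq:pointwise}
|\widehat G(x)|\geq\frac\Lambda{2|A|}\geq\frac12e^{-K}|A|^{-1/q}\quad\text{for every }x\in A .
\end{equation}
It remains to find a subset of small doubling whose density in $A$ is at least $e^{-\eps K-C}$.

\subsection{A first subset of small doubling}
Put $\alpha:=\frac12\min\{q-2,1\}$. For $|\sigma|,|\sigma'|\leq\one_A$ we have
\begin{equation}\label{eq:Holder}
\int_{\T^d}|\widehat\sigma|\,|\widehat{\sigma'}|^{q-1}\leq|A|^{q-1}\Big(\frac{\|\sigma\ast\sigma'\|_2^2}{|A|^3}\Big)^\alpha .
\end{equation}
To see this, put $u=|\widehat\sigma|/|A|$ and $v=|\widehat{\sigma'}|/|A|$. These functions are bounded by $1$, and their $\mathrm L^2$ norms for the measure $|A|\dd\xi$ are at most $1$. Now apply H\"older's inequality to $uv^{q-1}\leq(uv)v$ if $q\geq3$, and to $uv^{q-1}=(uv)^{q-2}u^{3-q}v$ if $q<3$.

By hypothesis $|A|^{q-1}\leq e^{qK}\Lambda^q$. Taking $\sigma=\sigma'=f$ in \eqref{eq:Holder} therefore gives $E_2(A)\geq e^{-qK/\alpha}|A|^3$. The Balog--Szemer\'edi--Gowers theorem \cite[Section 2.5]{TV06} now provides $A_0\subseteq A$ with
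\[ |A_0|\geq e^{-CK}|A|,\qquad|A_0+A_0|\leq e^{CK}|A| . \]

\subsection{Raising the density}
Suppose that $A_i\subseteq A$ has density $\delta_i:=|A_i|/|A|>0$. Define $\tau>0$ by $\tau^\alpha=2^{-q}\delta_ie^{-qK}$. Starting from $A$, repeatedly remove the intersection of the remaining set with a translate of $A_i$, as long as some such intersection has at least $\tau|A|$ points. Let $A_{i+1}$ be the set of removed points and $A''$ the remainder. Then $A_{i+1}$ is covered by at most $1/\tau$ translates of $A_i$, and
\begin{equation}\label{eq:overlap}
\|\one_{A_i}\ast\one_{A''}\|_2^2=\sum_{x\in\Z^d}|A''\cap(A_i+x)|^2\leq\tau|A|^3 .
\end{equation}

Choose $\sigma$ with $|\sigma|=\one_{A_i}$ and $\sigma\widehat G\geq0$. By \eqref{eq:pointwise} we have $\int\widehat\sigma\,G\geq\delta_i\Lambda/2$. Split $f=f\one_{A_{i+1}}+f\one_{A''}$. We estimate the first part by H\"older's inequality and \eqref{eq:extremal}, and the second by \eqref{eq:Holder} and \eqref{eq:overlap}. This gives
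\[ \frac{\delta_i}2\Lambda^q\leq\int|\widehat\sigma|\,|\widehat f|^{q-1}\leq2^{q-2}\Lambda^q\Big(\delta_i^{1/2}\delta_{i+1}^{(q-1)/2}+e^{qK}\tau^\alpha\Big). \]
The term containing $\tau$ equals $\delta_i\Lambda^q/4$, and so
\[ \delta_{i+1}\geq\frac1{16}\,\delta_i^{1/(q-1)} . \]
Since $q-1>1$, iteration yields
\[ \ln\frac1{\delta_i}\leq C(q-1)^{-i}K+C . \]
In particular, each step uses at most $e^{CK}$ translates. After $l\leq C\ln(1/\eps)$ steps the set $D:=A_l$ has density at least $e^{-\eps K-C}$, and it is covered by $e^{ClK}$ translates of $A_0$. Hence $|D+D|\leq e^{CK\ln(1/\eps)}|D|$. The lower bound for $|\widehat G|$ on $D$ follows from \eqref{eq:pointwise}.

\section{Proof of Theorem \ref{thm:sets}}

\subsection{The lower bound for $\gamma_q(S)$}
Let $S$ be as in part (1). For $\eps\in(0,1)$ and $c=c_q\eps^{14}$ put
\[ \gamma:=\min\Big\{\frac{(1-\eps)b}{\ln n},\ \frac cp\Big\}. \]
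Suppose that $|f|=\one_A$ with $\emptyset\neq A\subseteq S$, and let $W$ attain the maximum in \eqref{eq:main}. Since $1\leq|A\cap W|\leq n^{\dim W}$, we have $B^{(1-\eps)\dim W}\leq|A\cap W|^{-\gamma}$. Therefore
\[ \|\widehat f\|_q\leq|A|^{1/p}|A\cap W|^{-\gamma}\Big(\frac{|A\cap W|}{|A|}\Big)^\gamma=|A|^{1/p-\gamma}. \]
This is \eqref{eq:improved} for functions of constant modulus on their supports. The powers $S^l$ satisfy the same hypothesis as $S$, as one sees by counting the points of a flat fiber by fiber. The tensor power argument from Section \ref{sec:main} then gives \eqref{eq:improved} for all $f$.

Part (1) follows by taking $\eps=1/2$ and, for large $n$, also $\eps=(pb/(c_q\ln n))^{1/14}$.

Now let $S$ be as in part (2). We use an observation of Rabinowitz \cite{Rab89}. If two distinct points of $S$ were congruent modulo $n$, then the segment between them would contain at least $n+1$ points of $S$. Hence the points of $S$ have distinct residues modulo $n$. The lattice points of a flat $W$ occupy at most $n^{\dim W}$ residue classes, so part (1) applies to $S$.

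\subsection{The upper bound for $\gamma_q(S)$}
By convexity, $S$ contains a progression $x_0+jv$, $0\leq j<n$, with $v\neq0$. Fix $a>b$. By the sharpness and the dilation invariance of \eqref{eq:Beckner}, there is a smooth $\varphi$ with compact support in $(0,1)$ and $\|\widehat\varphi\|_q>e^{-a}\|\varphi\|_p$. Put $f(x_0+jv):=\varphi(j/n)$, and let $f$ vanish elsewhere. The map $\xi\mapsto v\cdot\xi$ from $\T^d$ to $\T$ preserves measure, so the norms of $f$ and $\widehat f$ depend only on $n$ and $\varphi$.

Let $1/s=1/p-a/\ln n$. Convergence of Riemann sums and Fatou's lemma give
\[ \liminf_{n\to\infty}n^{-1/p}\|\widehat f\|_q\geq\|\widehat\varphi\|_q,\qquad\lim_{n\to\infty}n^{-1/p}\|f\|_s=e^{-a}\|\varphi\|_p . \]
Thus \eqref{eq:improved} fails for $\gamma\geq a/\ln n$ once $n$ is large in terms of $a$ and $q$. This completes the proof of part (2).

\section{Proof of Corollary \ref{cor:energy}}

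Take $q=2\kappa$, so that $B^{-q}=M_\kappa$ and $\|\widehat{\one_A}\|_q\geq K^{-1/q}|A|^{1/p}$. Theorem \ref{thm:main}, applied with $\eps/2$ in place of $\eps$, gives a flat $W$ with
\[ B^{(1-\eps/2)\dim W}\Big(\frac{|A\cap W|}{|A|}\Big)^{c/p}\geq K^{-1/q}. \]
Both factors on the left are at most $1$, so each of them is at least $K^{-1/q}$. These two bounds imply the two assertions, since $(1-\eps/2)^{-1}\leq1+\eps$.

\section{Proof of Corollary \ref{cor:entropy}}

Put $\mu:=|f|^2$. By Theorem \ref{thm:main}, every $\sigma$ with $|\sigma|\leq\mu^{1/p}$ satisfies
\[ \|\widehat\sigma\|_q\leq\Theta:=\max_WB^{(1-\eps/2)\dim W}\|f\one_W\|_2^{2c/p}, \]
where $c=c_q(\eps/2)^{14}$. Every $\sigma$ with $|\sigma|\leq\mu^{1/2}$ satisfies $\|\widehat\sigma\|_2\leq1$. Complex interpolation, applied to the family $f\mu^{\theta z}$, gives
\[ \big\|\widehat{f\mu^{\theta t}}\big\|_{q_t}\leq\Theta^t,\qquad\frac1{q_t}=\frac12-\theta t,\qquad0\leq t\leq1 . \]
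Equality holds at $t=0$. Differentiating the logarithms of both sides there, we obtain
\[ -\theta\,\hh(|\widehat f|^2)-\theta\,\HH(|f|^2)\leq\ln\Theta . \]
Finally, $b/\theta\to\ln(e/2)$ as $q\to2^+$. We fix $q$, depending only on $\eps$, so close to $2$ that $(1-\eps/2)b/\theta\geq(1-\eps)\ln(e/2)$. The corollary follows.

\end{document}
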